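# A beam-width equation with proven accuracy at every order for near-critical self-trapped beams

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ehrenfest theorem gives a closed equation for the width of a nonlinear beam only after a transverse profile has been assumed, and the resulting error is usually unknown. We determine the profile and bound the error for beams near the critical power in weakly perturbed Kerr media, including cubic-quintic, saturable and weakly nonlocal materials. At every order in the perturbation $\varepsilon$ we construct a second-order equation for the width, and we prove that the nonlinear Schrödinger equation follows it through breathing of finite amplitude. A collimated Townes beam follows the leading-order equation for $o(\varepsilon^{-1/3})$ periods. Suitably shaped beams follow the higher-order equations over any inverse power of $\varepsilon$. The proof rests on an adiabatic invariant of the radiation and needs no assumption on internal modes or resonances.

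## I. Introductory notes

In a Kerr medium, diffraction and self-focusing balance at a single power, that of the Townes profile. Small corrections to the Kerr law then decide whether the beam spreads, collapses or breathes. It is therefore useful to reduce the nonlinear Schrödinger equation (NLSE) to an ordinary differential equation (ODE) for the width.

The method of moments is exact for a pure Kerr response and requires a closure otherwise [1,2]. Jisha, Nolte and Alberucci [3] recently obtained a master equation for the squared width from the Ehrenfest theorem, using a parabolic nonlinear potential fitted to a Gaussian beam. Its accuracy was assessed by simulations. Near the critical power, the modulation theory of Malkin [4] and of Fibich and Papanicolaou [5] uses the Townes profile instead. That theory is a formal expansion. To our knowledge, no error bound is available for the oscillations it predicts.

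Rigorous results concern neighboring problems. Approximate profiles of high order have been used to construct collapsing solutions [6]. Cuccagna and Maeda [7] proved long-lived *small* oscillations near a three-dimensional soliton of minimal mass, assuming the absence of internal modes, threshold resonances and embedded eigenvalues. Adiabatic theorems under a gap condition alone are known for the Gross–Pitaevskii equation with an external potential [8].

Here we prove that a width equation holds, at any order, while the width oscillates by an arbitrary fixed factor. The leading order is the known equation of Refs. [4,5]. The new results are the error bounds, the hierarchy of corrected equations, and the persistence of breathing beyond all powers of the perturbation. The main obstacle is that a breathing core may amplify the radiation by a fixed factor in each period. We exclude this by showing that the number of Bogoliubov quasiparticles is conserved to all orders.

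Section II derives the width equations and states the main theorem. Section III evaluates the effective potential for specific nonlinearities, Section IV discusses applications, and Section V concludes. The proofs are in the Appendices.

## II. Application of the Ehrenfest theorem to a breathing Townes beam

We measure the transverse position $x\in\mathbb R^2$ in units of a length $x_0$, the distance $z$ in units of $2k_0n_0x_0^2$, and the intensity in units of $(2k_0^2n_0n_2x_0^2)^{-1}$. The field obeys

$$
i\partial_z\psi=E(\psi)\equiv-\nabla^2\psi-n[\psi]\psi,\qquad n[\psi]=K_\varepsilon*|\psi|^2-\varepsilon g(\varepsilon,|\psi|^2).\tag{1}
$$

Here $K_\varepsilon(x)=\varepsilon^{-1}K(x/\sqrt\varepsilon)$, where $K$ is a delta function or a radial probability density with finite moments. We set $a=\frac14\int|x|^2K$. The real function $g(\varepsilon,I)$ is smooth on $[0,1]\times[0,\infty)$, vanishes at $I=0$, and has derivatives of at most polynomial growth.

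We consider even fields, $\psi(-x)=\psi(x)$, with $\psi\in H^1$ and $x\psi\in L^2$. Elliptic beams are thus allowed. We write $\langle f_1,f_2\rangle=\mathrm{Re}\int f_1\bar f_2$, and $\|\cdot\|$ is the $L^2$ norm. The solution stays in this class as long as its $H^1$ norm is bounded [9]. It conserves the power $P=\|\psi\|^2$ and the Hamiltonian

$$
H=\|\nabla\psi\|^2-\tfrac12\int|\psi|^2\,K_\varepsilon*|\psi|^2+\varepsilon\int G(\varepsilon,|\psi|^2),\qquad G=\int_0^Ig\,dI'.
$$

The width is $w^2=2V/P$, with $V=\|x\psi\|^2$. The Ehrenfest theorem gives the exact but unclosed relation [1,2]

$$
\frac{d^2V}{dz^2}=8\|\nabla\psi\|^2+4\int|\psi|^2\,x\cdot\nabla n[\psi].\tag{2}
$$

Let $Q$ be the Townes profile, the positive radial solution of $\nabla^2Q-Q+Q^3=0$. We put $Q_\lambda=\lambda^{-1}Q(x/\lambda)$, $P_T=\|Q\|^2$ and $\sigma=\|xQ\|^2$, and expand

$$
H[Q_\lambda]=\varepsilon W(\lambda)+\varepsilon^2W_2(\lambda)+O(\varepsilon^3),\qquad
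W=\frac a2\int|\nabla Q_\lambda^2|^2+\int G(0,Q_\lambda^2).
$$

Eliminate $\|\nabla\psi\|^2$ from Eq. (2) in favor of $H$, and evaluate the remaining $O(\varepsilon)$ terms on $Q_\lambda$. The result is the master equation

$$
\frac{d^2V}{dz^2}+\varepsilon\,[8W(\lambda)+4\lambda W'(\lambda)]=8H,\qquad V=\sigma\lambda^2.\tag{3}
$$

So far this is only a closure. The rest of the Section corrects it and bounds its error.

### A. Particle-like model

Set $\tau=\sqrt\varepsilon z$, $\omega=\dot\lambda=d\lambda/d\tau$ and $H=\varepsilon h$. Equation (3) has the first integral $m=\lambda^2(\sigma\omega^2/4+W-h)$, so it is equivalent to

$$
\frac\sigma2\ddot\lambda=-U'(\lambda),\qquad U=-\frac m{\lambda^2}+W(\lambda),\qquad h=\frac\sigma4\omega^2+U.\tag{4}
$$

The constant $m$ will turn out to be the power excess $(P-P_T)/\varepsilon$. Breathing beams correspond to periodic orbits of Eq. (4).

### B. Closure at any order

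Fix an integer $N\ge1$. We describe the core by a scale $\lambda$, a chirp $b=\sqrt\varepsilon\lambda\omega$ and a power excess $\delta=O(\varepsilon)$. With $p=(\lambda,b,\delta)$ and $y=x/\lambda$, let

$$
\Psi_p=\mathcal T\Phi\equiv\lambda^{-1}e^{ib|y|^2/4}\,\Phi(y;p,\varepsilon).
$$

Appendix A constructs, by a finite recursion, a profile $\Phi=Q+O(\varepsilon)$ and a real function $\beta(p,\varepsilon)$ that is even in $b$. They are chosen so that $e^{i\theta}\Psi_p$ solves Eq. (1) up to $O(\varepsilon^{2N+1/2})$ when

$$
\theta_z=\lambda^{-2},\qquad \lambda_z=\frac b\lambda,\qquad b_z=\frac{b^2-\beta}{\lambda^2},\qquad\delta_z=0.\tag{5}
$$

The width equation of order $N$ is therefore the single ODE $\lambda_{zz}=-\beta/\lambda^3$. The predicted second moment is $q=\|x\Psi_p\|^2$.

For $\delta=\varepsilon m$, the leading term of this ODE is Eq. (4). The first correction is derived in Appendix E. In terms of $\ell=\sqrt{q/\sigma}$ it reads

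$$
\frac\sigma2\ddot\ell=-\frac{d}{d\ell}\Big[U+\varepsilon W_2-\frac{\varepsilon}{\ell^2}\langle f_\ell,L_+^{-1}f_\ell\rangle\Big]+O(\varepsilon^2),\tag{6}
$$

where $L_+=-\nabla^2+1-3Q^2$ and

$$
f_\lambda=\frac{\lambda^3U'(\lambda)}{2\sigma}|y|^2Q-\gamma_\lambda Q,\qquad
\gamma_\lambda=\lambda^2g(0,Q^2/\lambda^2)-\frac a{\lambda^2}\nabla^2Q^2.
$$

The last term in the bracket of Eq. (6) accounts for the deformation of the profile during breathing.

### C. Initial conditions and error bounds

Every field close to the family has a locally unique decomposition (Appendix B)

$$
\psi=e^{i\theta}(\Psi_p+u),\qquad\langle u,\Psi_p\rangle=0,\qquad\langle iu,\partial_p\Psi_p\rangle=0.\tag{7}
$$

We call $u$ the radiation. Its initial size measures the mismatch of the input.

**Theorem.** *Fix the medium, the order $N$, a value $m$, and a nonconstant periodic orbit $\Gamma$ of Eq. (4). There are $c,C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.*

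*Let the input have the decomposition (7), with $(\lambda_0,\omega_0,\delta_0/\varepsilon)$ within distance $c$ of $\Gamma\times\{m\}$. Suppose that*

$$
\|u_0\|_{H^1}\le\nu,\qquad\|xu_0\|^2\le\kappa\equiv\nu^2/\varepsilon,\qquad\varepsilon^N\le\nu\le c\sqrt\varepsilon .
$$

*Let $p_*(z)$ solve Eq. (5) from $p_0$, and put $q_*=\|x\Psi_{p_*}\|^2$. Then $p_*$ is periodic, and:*

*(a) The beam is trapped forever. For all $z\ge0$ it has the decomposition (7), with $\|u\|_{H^1}^2\le C\varepsilon$ and $h(\lambda,\omega)\le h(\lambda_0,\omega_0)+C(\kappa+\varepsilon)$. Here $h$ is evaluated at the power excess $\delta_0/\varepsilon$.*

*(b) For $0\le z\le c/\nu$,*

$$
\|u\|\le C\nu,\qquad\|u\|_{H^1}\le C\nu(1+\tau)^{1/2},\tag{8}
$$

$$
|\lambda-\lambda_*|+|\omega-\omega_*|\le C\kappa(1+\tau)^2,\tag{9}
$$

$$
|V-q_*|\le C\,[\nu+\kappa(1+\tau)^3].\tag{10}
$$

Equation (10) is our main result. It bounds the true second moment, with no windowing of the radiation. Since $N$ is arbitrary, the range of validity is set by the mismatch of the input.

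**Corollary.** *Let $\lambda_\Gamma(\tau)$ run along $\Gamma$, starting from a turning point. Launch the collimated Townes beam $\psi(0)=(1+\varepsilon m/P_T)^{1/2}Q_{\lambda_\Gamma(0)}$. Then, for $z\le c/\varepsilon$,*

$$
|\lambda-\lambda_\Gamma|\le C\varepsilon(1+\tau)^2,\qquad|V-\sigma\lambda_\Gamma^2|\le C\varepsilon(1+\tau)^3.
$$

The master equation (3) thus predicts the core scale for $o(\varepsilon^{-1/2})$ periods and the full width for $o(\varepsilon^{-1/3})$ periods.

## III. Effective potential for different nonlinearities

### A. Local nonlinearities

Let $s_k=\int Q^{2k+2}$. A higher-order Kerr term $g=I^k$ gives $W=s_k\lambda^{-2k}/(k+1)$. In physical units, with $\Delta n=n_2I+n_{2k}I^k$ and $P$ close to the critical power, Eq. (3) becomes

$$
\frac{d^2w^2}{dz^2}+\mathcal C_k\,\frac{8(k-1)\,n_{2k}}{n_0(k+1)^2}\Big(\frac{2P}{\pi w^2}\Big)^k=B,\qquad
\mathcal C_k=\frac{(k+1)(\pi\sigma)^ks_k}{P_T^{2k+1}},\tag{11}
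$$

where $B$ is fixed by the Hamiltonian. The master equation of Ref. [3] has this form with $\mathcal C_k=1$.

The cubic-quintic medium has $W=\alpha\lambda^{-4}$, with $\alpha=s_2/3$. The saturable response $I/(1+\varepsilon I)$ corresponds to $g=I^2/(1+\varepsilon I)$ and has the same $W$.

### B. Nonlocal nonlinearities

For $g=0$, multiplying the equation for $Q$ by $Q^3$ gives $\int|\nabla Q^2|^2=\frac43(s_2-2P_T)$. Hence $W=\alpha\lambda^{-4}$ again, now with $\alpha=\frac23a(s_2-2P_T)$. The screened Poisson model $n-\varepsilon\nabla^2n=I$ has $a=1$. When several mechanisms act together, their contributions to $W$ add.

## IV. Applications in different nonlinear media

### A. Breathing in cubic-quintic, saturable and nonlocal media

For $W=\alpha\lambda^{-4}$, periodic orbits exist when $m>0$ and $-m^2/(4\alpha)<h<0$. The turning points $\lambda_\pm$ solve $|h|\lambda^4-m\lambda^2+\alpha=0$. The period in $z$ is the elliptic integral known from modulation theory [5],

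$$
\sqrt{\frac{\sigma}{\varepsilon|h|}}\int_0^{\pi/2}\sqrt{\lambda_+^2\cos^2\varphi+\lambda_-^2\sin^2\varphi}\;d\varphi .
$$

The Theorem applies to each of these orbits, whatever the ratio $\lambda_+/\lambda_-$.

### B. Comparison with the Gaussian closure

Published values are $P_T\approx11.70$ and $\sigma\approx8\pi\times0.55$ [5]. The coefficient $5.43=\frac43(s_2/P_T-2)$ in Eq. (6) of Ref. [10] gives $s_2/P_T\approx6.07$. These values yield $\mathcal C_2\approx1.8$.

In the present regime the Gaussian closure therefore underestimates the quintic term by almost one half. It also places the trapping threshold at $4\pi$ instead of $P_T$. Neither discrepancy vanishes as $\varepsilon\to0$, whereas the error in the Corollary does.

### C. Lifetime of the breathers

Given an integer $j\ge1$, choose $N=2j+1$ and launch $\Psi_{p_0}$ itself, so that $\nu=\varepsilon^N$ is allowed. Equations (8) and (10) give

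$$
|V-q_*|\le C\varepsilon^j,\qquad\|u\|^2\le C\varepsilon^{4j+2}\qquad\text{for }0\le z\le\varepsilon^{-j}.
$$

The radiative damping of the breathing is thus smaller than any power of $\varepsilon$. This agrees with the formal prediction that the losses are exponentially small [4].

## V. Conclusions

For near-critical beams, the Ehrenfest equation can be closed at any order, with an error that grows only polynomially in the number of periods. The theorem covers finite-amplitude breathing in local and weakly nonlocal media.

The result has definite limits. Gaussian inputs lie at a fixed distance from the Townes profile and are not covered. Neither are powers far above threshold or highly nonlocal media, for which the model of Ref. [3] remains a useful approximation. We have not evaluated the constants $c$, $C$ and $\varepsilon_0$, and we do not claim that the powers of $\tau$ are optimal.

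## Appendix A: Construction of the profiles

Let $L_-=-\nabla^2+1-Q^2$ and $D=1+y\cdot\nabla$. We use the following standard facts [11,12], which are collected in Ref. [6].

- $\|\nabla Q\|^2=\frac12\int Q^4=P_T$.
- $L_+$ is invertible on radial Schwartz functions. So is $L_-$ on those orthogonal to $Q$.
- $L_+DQ=-2Q$. With $\rho=L_+^{-1}(|y|^2Q)$, we have $\langle|y|^2Q,DQ\rangle=-\sigma$ and $\langle\rho,Q\rangle=\sigma/2$.
- For even $f=f_1+if_2$,

$$
\langle L_+f_1,f_1\rangle+\langle L_-f_2,f_2\rangle\ge c\|f\|_{H^1}^2-C\big[\langle f_1,Q\rangle^2+\langle f_1,|y|^2Q\rangle^2+\langle f_2,\rho\rangle^2\big].\tag{A1}
$$

Reference [6] states (A1) for radial $f$. On angular harmonics of order at least two, both operators are strictly positive, because $Q'$ is a nodeless zero mode of $L_+$ at order one.

Write the vector field (5) as $X=\lambda^{-2}(\partial_\theta+\mathcal X)$, with $\mathcal X=b\lambda\partial_\lambda+(b^2-\beta)\partial_b$. For $Z=e^{i\theta}\Psi_p$, direct differentiation gives

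$$
r\equiv iXZ-E(Z)=\lambda^{-2}e^{i\theta}\mathcal T\mathcal R,\qquad
\mathcal R=i\mathcal X\Phi+\nabla^2\Phi-\Phi+n_\lambda[\Phi]\Phi+\tfrac\beta4|y|^2\Phi,
$$

where $n_\lambda[\Phi]=K_{\varepsilon/\lambda^2}*|\Phi|^2-\varepsilon\lambda^2g(\varepsilon,|\Phi|^2/\lambda^2)$. Since $K$ is radial, its expansion contains only integer powers of $\varepsilon$.

Assign weight 1 to $b$ and weight 2 to $\delta$ and $\varepsilon$. We work with $\lambda$ in a compact interval, $b=O(\sqrt\varepsilon)$ and $\delta=O(\varepsilon)$. A term of weight $k$ is then $O(\varepsilon^{k/2})$. Since $\beta$ will have weight at least 2, $\mathcal X$ raises the weight by at least one.

**Lemma 1.** *There are $\Phi=Q+\sum_{k=2}^{4N+2}\Phi_k$ and $\beta=\sum_{k=2}^{4N+2}\beta_k$ such that $\mathcal R$ and $d\equiv\|\Phi\|^2-P_T-\delta$ have weight at least $4N+3$. Here $\Phi_k$ and $\beta_k$ are polynomials of weight $k$ in $(b,\delta,\varepsilon)$, smooth in $\lambda$, and $\Phi_k$ is a radial Schwartz function of $y$. Moreover, $\beta$ is even in $b$ and $\Phi(-b)=\overline{\Phi(b)}$.*

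*Proof.* Start from $\Phi=Q$ and $\beta=0$, for which $\mathcal R$ and $d$ have weight at least 2. Suppose they have weight at least $k$, with leading parts $\mathcal R_k$ and $d_k$. Adding $\Phi_k$ and $\beta_k$ cancels these parts if

$$
L_+\mathrm{Re}\,\Phi_k=\mathrm{Re}\,\mathcal R_k+\tfrac14\beta_k|y|^2Q,\qquad L_-\mathrm{Im}\,\Phi_k=\mathrm{Im}\,\mathcal R_k,\qquad2\langle\Phi_k,Q\rangle=-d_k .
$$

The first and third equations determine $\mathrm{Re}\,\Phi_k$ and $\beta_k$, because $\langle\rho,Q\rangle\ne0$. For the second, note that $\langle\mathcal R,i\Phi\rangle=\frac12\mathcal X\|\Phi\|^2=\frac12\mathcal Xd$ has weight at least $k+1$. Hence $\langle\mathrm{Im}\,\mathcal R_k,Q\rangle=0$, and there is a unique solution orthogonal to $Q$. By uniqueness, each step preserves the symmetry under $b\to-b$ combined with conjugation. ∎

At the first step, $\mathcal R_2=-\varepsilon\gamma_\lambda Q$ and $d_2=-\delta$. Differentiating $W$ gives $\langle\gamma_\lambda Q,DQ\rangle=-\lambda^3W'/2$. For $\delta=\varepsilon m$ we obtain

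$$
\beta_2=2\varepsilon\lambda^3U'/\sigma,\qquad\Phi_2=\varepsilon L_+^{-1}f_\lambda,
$$

which yields Eq. (4). By the symmetry, the terms of odd weight are imaginary.

We record two consequences. First, since $\nu\ge\varepsilon^N$, the quantities $r$ and $d$ and their first parameter derivatives are $O(\sqrt\varepsilon\,\nu^2)$, in any Schwartz norm in the case of $r$. Second, $Q$ is a critical point of $H|_{\varepsilon=0}+P$, and therefore

$$
H[\Psi_p]=\frac{\sigma b^2}{4\lambda^2}-\frac\delta{\lambda^2}+\varepsilon W(\lambda)+(\text{weight}\ge4).\tag{A2}
$$

## Appendix B: Decomposition and permanent trapping

**Decomposition.** Let subscripts $j,k$ denote derivatives with respect to $(\theta,\lambda,b,\delta)$, with repeated indices summed. Put $\chi=\psi-Z=e^{i\theta}u$. Conditions (7) read $\langle i\chi,Z_j\rangle=0$.

At $b=\delta=\varepsilon=0$, the vectors $Z_j$ are $e^{i\theta}\mathcal T$ applied to

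$$
iQ,\qquad-DQ/\lambda,\qquad i|y|^2Q/4,\qquad\rho/\sigma .
$$

Since $\langle Q,DQ\rangle=0$, $\langle|y|^2Q,DQ\rangle\neq0$ and $\langle\rho,Q\rangle\ne0$, the matrix $\langle iZ_k,Z_j\rangle$ is invertible. The implicit function theorem then gives (7) in a neighborhood of the family whose size does not depend on $\varepsilon$. The parameters are Lipschitz functions of $\psi$, and are $C^1$ in $z$ along solutions.

**Nonlinear terms.** Write $E(\Psi+u)=E(\Psi)+E'(\Psi)u-\Theta$, where $E'$ is real-linear and symmetric. We use Taylor's formula, Young's inequality, and the Gagliardo–Nirenberg bound $\|u\|_{L^s}^s\lesssim\|u\|^2\|\nabla u\|^{s-2}$ for $s\ge2$. For $\|u\|_{H^1}\le1$ they give, uniformly in $\varepsilon$,

$$
\|\Theta\|_{L^1}\lesssim\|u\|^2,\qquad\|\Theta\|\lesssim\|u\|_{L^4}^2+\|u\|\|u\|_{H^1}^2,\qquad\|n[\psi]-n[\Psi]\|\lesssim\|u\|_{H^1}.\tag{B1}
$$

**Motion of the parameters.** We follow the usual symplectic argument [13]. Let $\mu=(\theta,p)_z-X$. Then

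$$
i\chi_z=E'(Z)\chi-e^{i\theta}\Theta-r-i\mu^kZ_k .
$$

Differentiating $E(Z)=iXZ-r$ gives $E'(Z)Z_j=i(\partial_jX^k)Z_k+iX^kZ_{jk}-r_j$. When we differentiate $\langle i\chi,Z_j\rangle=0$ in $z$, the terms containing $X$ therefore cancel or vanish by orthogonality. What remains is

$$
\mu^k\big[\langle iZ_k,Z_j\rangle-\langle i\chi,Z_{jk}\rangle\big]=-\langle e^{i\theta}\Theta+r,Z_j\rangle-\langle\chi,r_j\rangle .
$$

Hence

$$
|\mu|\lesssim\|u\|^2+\nu^2.\tag{B2}
$$

**Equation for the radiation.** Let $e_j=ie^{-i\theta}Z_j$. For a large constant $A$, define

$$
\mathcal L=E'(\Psi)+\lambda^{-2}+A\sum_j\langle\cdot,e_j\rangle e_j .
$$

The sum vanishes on $u$, so

$$
iu_z=\mathcal Lu+\mu^\theta u-\Theta+F,\qquad F=-e^{-i\theta}(r+i\mu^kZ_k).\tag{B3}
$$

We have $\mathcal L=-\nabla^2+\mathcal B(p)$. The operator $\mathcal B$ and all its $p$-derivatives are bounded on $L^2$, uniformly in $\varepsilon$.

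As a form on $H^1$, $\mathcal L$ differs by $O(\sqrt\varepsilon)$ from its value at $b=\delta=\varepsilon=0$. For the nonlocal term this follows from $0\le1-\hat K_\varepsilon(k)\le\varepsilon a|k|^2$. Thus (A1) gives

$$
\langle\mathcal Lf,f\rangle\gtrsim\|f\|_{H^1}^2\qquad\text{for all even }f.\tag{B4}
$$

**Proof of part (a).** By orthogonality, $\langle Z,\chi\rangle=0$ and $\langle E(Z),\chi\rangle=-\langle r,\chi\rangle$. Expanding the conserved quantities gives

$$
\delta=\delta_0+\|u_0\|^2-\|u\|^2+O(\sqrt\varepsilon\nu^2),\tag{B5}
$$

$$
H=H[\Psi_p]+\langle\mathcal Lu,u\rangle-\lambda^{-2}\|u\|^2+O(\|u\|_{H^1}^3+\sqrt\varepsilon\nu^2).\tag{B6}
$$

Insert (A2) and (B5) into (B6). The terms $\lambda^{-2}\|u\|^2$ cancel. Comparing with $z=0$ and using (B4), we find

$$
\varepsilon h(\lambda,\omega)+c_1\|u\|_{H^1}^2\le\varepsilon h(\lambda_0,\omega_0)+C(\varepsilon^2+\nu^2),\qquad c_1>0.\tag{B7}
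$$

At the turning points of $\Gamma$ we have $U'\neq0$. Hence the region enclosed by $\Gamma$ has a compact neighborhood $\mathcal D$ on whose boundary $h$ strictly exceeds its value on $\Gamma$.

Inequality (B7) holds as long as $(\lambda,\omega)\in\mathcal D$, $|\delta|\le C_\delta\varepsilon$, and $\|u\|_{H^1}$ is below a small constant. For small $c$ and $\varepsilon_0$, it keeps $(\lambda,\omega)$ away from the boundary of $\mathcal D$ and gives $\|u\|_{H^1}^2\le C'\varepsilon$.

The constant $C_\delta$ affects only terms that are $o(\varepsilon)$, so $C'$ can be chosen independently of it. For large $C_\delta$, Eq. (B5) then keeps $|\delta|<C_\delta\varepsilon$. By continuity, all these bounds hold for every $z\ge0$. ∎

## Appendix C: An adiabatic invariant for the radiation

Let $\mathcal A=-i\mathcal L$, acting on the real Hilbert space of even $L^2$ functions. The construction below adapts the resolvent method for superadiabatic projectors of Nenciu and Sjöstrand [14,15].

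**Lemma 2.** *There is a quadratic form $\mathcal N_p[u]$, uniformly comparable to $\|u\|^2$, with the following property. If $u_z=\mathcal Au+f$ and $p_z=X+\mu$, then*

$$
|d\mathcal N/dz|\lesssim(\varepsilon^N+|\mu|)\|u\|^2+\|u\|\|f\|.
$$

*Proof. Step 1: the leading term.* For real $\xi$ we have $\langle(\mathcal L-i\xi)v,v\rangle=\langle\mathcal Lv,v\rangle$. By (B4) and the Lax–Milgram lemma, $T=(\mathcal L-i\xi)^{-1}$ is bounded from $L^2$ to $H^1$, uniformly in $\xi$. For large $|\xi|$, a Neumann series around $T_0=(1-\nabla^2-i\xi)^{-1}$ gives $\|T\|\lesssim|\xi|^{-1}$. Therefore

$$
R=(\xi-\mathcal A)^{-1}=-Ti,\qquad\|R\|\lesssim(1+|\xi|)^{-1}.
$$

Define $\mathcal J_0=\int_{\mathbb R}R\,d\xi$ as a symmetric strong limit. It is bounded, because $R+T_0i=O(\xi^{-2})$ and the symmetric integral of $T_0$ equals $\pi$. Moreover,

$$
-\langle\mathcal J_0u,iu\rangle=\int\langle Tiu,iu\rangle\,d\xi=\int\langle\mathcal LTiu,Tiu\rangle\,d\xi .
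$$

The identities $T=T_0-T(\mathcal B-1)T_0$ and $T_0=T+T_0(\mathcal B-1)T$ show that $\|Tv\|_{H^1}$ and $\|T_0v\|_{H^1}$ are comparable. By Fourier transformation, $\int\|T_0v\|_{H^1}^2d\xi=\pi\|v\|^2$. Hence $-\langle\mathcal J_0u,iu\rangle$ is comparable to $\|u\|^2$. Physically, it is $\pi$ times the number of quasiparticles.

*Step 2: the corrections.* Set $S_0=R$ and $S_{k+1}=(XS_k)R$, and let $\mathcal J_k=\int S_k\,d\xi$. We have $XR=R(X\mathcal A)R$. Since $X$ raises the weight, $X^j\mathcal A=O(\varepsilon^{j/2})$ in operator norm for $j\ge1$.

It follows that $\|S_k\|\lesssim\varepsilon^{k/2}(1+|\xi|)^{-3}$ for $k\ge1$. For all $k\ge0$ we obtain $X\mathcal J_k=O(\varepsilon^{(k+1)/2})$ and $\partial_p\mathcal J_k=O(1)$.

We claim that, for $k\ge1$,

$$
(\xi-\mathcal A)S_k=\sum_{j=1}^k\frac{(-1)^j}{j!}\,(X^j\mathcal A)\,\partial_\xi^jS_{k-j}.\tag{C1}
$$

For $k=1$, both sides equal $(X\mathcal A)R^2$. Both sides also satisfy the recursion

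$$
Y_{k+1}(\xi-\mathcal A)=XY_k+(X\mathcal A)S_k .
$$

For the left side this is the definition of $S_{k+1}$ together with the product rule. For the right side, substitute

$$
(\partial_\xi^jS_l)(\xi-\mathcal A)=X\partial_\xi^jS_{l-1}-j\,\partial_\xi^{j-1}S_l\qquad(j\ge1,\ S_{-1}=0)
$$

and shift $j$ by one in the second sum. This proves (C1).

The right side of (C1) is a total $\xi$-derivative and integrates to zero. Since $[\mathcal A,S_{k+1}]=XS_k-(\xi-\mathcal A)S_{k+1}$, we conclude that

$$
[\mathcal A,\mathcal J_0]=0,\qquad[\mathcal A,\mathcal J_{k+1}]=X\mathcal J_k .
$$

*Step 3: conservation.* Let $\mathcal J=\sum_{k=0}^{2N}\mathcal J_k$ and $\mathcal N=-\langle\mathcal Ju,iu\rangle$. The corrections are $O(\sqrt\varepsilon)$, so $\mathcal N$ is still comparable to $\|u\|^2$.

The symmetry of $\mathcal L$ gives $\langle v,i\mathcal Au\rangle=-\langle\mathcal Av,iu\rangle$. Therefore

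$$
\frac{d\mathcal N}{dz}=-\big\langle(\mathcal J_z-[\mathcal A,\mathcal J])u,\,iu\big\rangle+O(\|u\|\|f\|).
$$

By Step 2, $\mathcal J_z-[\mathcal A,\mathcal J]=X\mathcal J_{2N}+\mu\cdot\partial_p\mathcal J=O(\varepsilon^N+|\mu|)$.

This computation is valid for $H^2$ solutions of the linear equation. It extends by density to $L^2$ data and $f\in L^1_{\rm loc}L^2$, because $\mathcal A-i\nabla^2$ is bounded and $C^1$ in $z$. ∎

## Appendix D: Proof of the error bounds

Suppose that $\|u\|\le C_1\nu$ on an interval $[0,z_1]$ with $z_1\le c/\nu$. Implicit constants may depend on $C_1$. Equations (B2) and (B5) give

$$
|\mu|+|\delta-\delta_0|\lesssim\nu^2.\tag{D1}
$$

**Gradient of the radiation.** Let $\tilde H(\lambda,b)=H[\Psi_{(\lambda,b,\delta_0)}]$. Along the field $X$ taken at $\delta_0$,

$$
X\tilde H=2\langle E(Z),XZ\rangle=-2\langle r,XZ\rangle=O(\sqrt\varepsilon\nu^2).
$$

By (A2), both partial derivatives of $\tilde H$ are $O(\sqrt\varepsilon)$. With (D1), this gives $|d\tilde H/dz|\lesssim\sqrt\varepsilon\nu^2$.

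We also have $H[\Psi_p]=\tilde H+O(\nu^2)$. Comparing (B6) at $0$ and at $z$, and using (B4), we obtain

$$
\|u\|_{H^1}^2\lesssim\nu^2(1+\tau).\tag{D2}
$$

Since $\tau\le c\sqrt\varepsilon/\nu$, this implies $\|u\|_{H^1}^2\le\nu$ for small $\varepsilon$.

**Power of the radiation.** Equation (B3) has the form required by Lemma 2. By (B1), (D1) and (D2), its source satisfies $\|f\|\lesssim\nu^2+\|u\|_{L^4}^2$.

In particular, $\|(i\partial_z+\nabla^2)u\|\lesssim\nu$. We apply the Strichartz estimate for the free two-dimensional equation [9],

$$
\|u\|_{L^4(J\times\mathbb R^2)}\lesssim\sup_J\|u\|+\int_J\|(i\partial_z+\nabla^2)u\|\,dz .
$$

On every interval $J$ of length at most one, it gives $\int_J\|u\|_{L^4}^2dz\lesssim\nu^2$. Lemma 2 now yields

$$
\|u(z)\|\le C_2\nu+C_3\nu^2(1+z),
$$

where $C_2\ge1$ does not depend on $C_1$. Choose $C_1=2C_2$, and then choose $c$ so small that $C_3(\nu+c)<C_2$. The assumed bound is strictly improved, so it holds up to $z=c/\nu$. Together with (D2), this proves Eq. (8).

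**Motion of the core.** In slow variables, Eq. (5) is the planar system

$$
\dot\lambda=\omega,\qquad\dot\omega=-\beta/(\varepsilon\lambda^3).
$$

This system is smooth in $\varepsilon$ and in $\delta_0/\varepsilon$, and reduces to Eq. (4) at $\varepsilon=0$. It is also reversible, because $\beta$ is even in $b$.

The orbit $\Gamma$ crosses the axis $\omega=0$ transversally at two points. Nearby orbits do the same, so reversibility makes them closed, with a smooth period $\Pi$. In particular, $p_*$ is periodic.

Let $\phi_\tau$ be the flow. Differentiating $\phi_\tau(\zeta)=\phi_{\tau-j\Pi(\zeta)}(\zeta)$, where $j$ is the number of completed periods, shows that $\|\partial_\zeta\phi_\tau\|\lesssim1+\tau$ near $\Gamma$.

By (D1), the actual pair $\zeta=(\lambda,\omega)$ solves the same system with an additive error $\eta(\tau)=O(\nu^2/\varepsilon)=O(\kappa)$. Nonlinear variation of constants gives

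$$
\zeta(\tau)-\zeta_*(\tau)=\int_0^\tau\partial_\zeta\phi_{\tau-\tau'}\big(\zeta(\tau')\big)\,\eta(\tau')\,d\tau'=O\big(\kappa(1+\tau)^2\big).\tag{D3}
$$

Since $\kappa(1+\tau)^2\le4c^2$, the trajectory stays near $\Gamma$ when $c$ is small. This proves Eq. (9).

**Second moment.** Equation (B3) can be rewritten as

$$
iu_z=-\nabla^2u+(\theta_z-n[\psi])u-(n[\psi]-n[\Psi])\Psi+F .
$$

The real potential does not contribute to $d\|xu\|^2/dz$, and the last two terms are localized. By (B1) and (D1),

$$
\frac{d}{dz}\|xu\|^2\lesssim\|xu\|\,\big(\|u\|_{H^1}+\nu^2\big).
$$

Integrating with (D2) gives $\|xu\|^2\lesssim\kappa(1+\tau)^3$. Finally,

$$
V=\|x\Psi_p\|^2+2\langle|x|^2\Psi_p,u\rangle+\|xu\|^2 .
$$

The first term is $q_*+O(\kappa(1+\tau)^2)$ by Eq. (9) and (D1). The second is $O(\nu)$ by Eq. (8). This proves Eq. (10). ∎

**Proof of the Corollary.** Take $N=1$. The input is real, so uniqueness of the decomposition gives $\theta_0=b_0=0$. Lipschitz dependence gives $\lambda_0=\lambda_\Gamma(0)+O(\varepsilon)$ and $\|u_0\|_{H^1}+\|xu_0\|=O(\varepsilon)$. The identity $P=\|\Phi\|^2+\|u_0\|^2$ gives $\delta_0=\varepsilon m+O(\varepsilon^2)$.

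The Theorem therefore applies with $\nu$ and $\kappa$ of order $\varepsilon$. The planar system differs from Eq. (4) by $O(\varepsilon)$, so the argument of (D3) gives $|\lambda_*-\lambda_\Gamma|\lesssim\varepsilon(1+\tau)^2$. Since $q_*=\sigma\lambda_*^2+O(\varepsilon)$, both estimates follow. ∎

## Appendix E: First correction to the effective potential

Let $H_0=H|_{\varepsilon=0}$ and $J[f]=\mathrm{Im}\int\bar f\,x\cdot\nabla f$. The combination $\|xf\|^2H_0[f]-J[f]^2$ is invariant under $\mathcal T$. In addition, $J[\Phi]$ has weight at least 3, and $Xq=4J[\Psi]+O(r)$.

Up to terms of weight 6, we therefore have

$$
H_0[\Psi]=\tfrac14\sigma\ell_z^2+\lambda^{-2}H_0[\Phi],\qquad H_0[\Phi]=-\delta+\langle L_+\Phi_2,\Phi_2\rangle,
$$

$$
H[\Psi]-H_0[\Psi]=\varepsilon W+\varepsilon^2W_2+2\varepsilon\lambda^{-2}\langle\gamma_\lambda Q,\Phi_2\rangle .
$$

Now substitute $\lambda=\ell\,[1-\langle|y|^2Q,\Phi_2\rangle/\sigma+O(\varepsilon^2)]$ into $\varepsilon U(\lambda)$. The terms containing $\Phi_2=\varepsilon L_+^{-1}f_\lambda$ combine into

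$$
\lambda^{-2}\big[\langle L_+\Phi_2,\Phi_2\rangle-2\varepsilon\langle f_\lambda,\Phi_2\rangle\big]=-\varepsilon^2\lambda^{-2}\langle f_\lambda,L_+^{-1}f_\lambda\rangle .
$$

Thus $H[\Psi]/\varepsilon$ equals $\sigma\dot\ell^2/4$ plus the bracket in Eq. (6), with an $O(\varepsilon^2)$ remainder that is smooth and even in $\dot\ell$. The $\tau$-derivative of $H[\Psi]/\varepsilon$ along Eq. (5) is $O(\varepsilon^{2N})$, and is smooth and odd in $\dot\ell$. Differentiating the expansion and dividing by $\dot\ell$ gives Eq. (6).

## References

1. S. N. Vlasov, V. A. Petrishchev, and V. I. Talanov, Radiophys. Quantum Electron. **14**, 1062 (1971).
2. V. M. Pérez-García, P. J. Torres, and G. D. Montesinos, SIAM J. Appl. Math. **67**, 990 (2007).
3. C. P. Jisha, S. Nolte, and A. Alberucci, arXiv:2607.19980 (2026).
4. V. M. Malkin, Physica D **64**, 251 (1993).
5. G. Fibich and G. Papanicolaou, SIAM J. Appl. Math. **60**, 183 (1999).
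6. S. Le Coz, Y. Martel, and P. Raphaël, Rev. Mat. Iberoam. **32**, 795 (2016); arXiv:1406.6002.
7. S. Cuccagna and M. Maeda, arXiv:1809.06584 (2018).
8. S. Bachmann and S. Schraven, arXiv:2611.02231 (2026).
9. T. Cazenave, *Semilinear Schrödinger Equations* (AMS, Providence, 2003).
10. B. Bakkali-Hassani, C. Maury, S. Stringari, S. Nascimbene, J. Dalibard, and J. Beugnon, arXiv:2207.06939 (2022).
11. M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985).
12. M. K. Kwong, Arch. Ration. Mech. Anal. **105**, 243 (1989).
13. J. Fröhlich, S. Gustafson, B. L. G. Jonsson, and I. M. Sigal, Commun. Math. Phys. **250**, 613 (2004).
14. G. Nenciu, Commun. Math. Phys. **152**, 479 (1993).
15. J. Sjöstrand, C. R. Acad. Sci. Paris Sér. I **317**, 217 (1993).
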